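# Hitting times for transversals and covers in Latin squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reveal the cells of an arbitrary Latin square of order $n$ in a uniformly random order. We prove that, with high probability, as soon as every row, column and symbol has been seen, the revealed cells contain a partial transversal of size $n-1$ and a cover of size at most $n+1$. In particular, Montgomery's theorem on the Ryser–Brualdi–Stein conjecture remains true in a random set of cells, with sharp threshold $(\log n)/n$. For the table of any finite group satisfying the Hall–Paige condition, a full transversal appears at the same moment with high probability.

## 1. Introduction

A *line* of a Latin square is the set of cells in one row, in one column, or containing one symbol. A set of cells is a *partial transversal* if it meets every line at most once, a *cover* if it meets every line at least once, and a *transversal* if it is both. For even $n$, the addition table of $\mathbb Z_n$ has no transversal. In a general square of order $n$, one can therefore ask only for a partial transversal of size $n-1$ and a cover of size $n+1$.

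Let $H$ be a Latin square of order $n$. Order its cells uniformly at random, and let $H_t$ consist of the first $t$ cells. Define
$$
\begin{aligned}
\tau_1&:=\min\{t: H_t\text{ meets every line}\},\\
\tau_{\rm C}&:=\min\{t: H_t\text{ contains a cover of size at most }n+1\},\\
\tau_{\rm T}&:=\min\{t: H_t\text{ contains a transversal}\},
\end{aligned}
$$
with $\min\varnothing=\infty$. For every ordering, $\tau_1\le\tau_{\rm C}\le\tau_{\rm T}$.

The Ryser–Brualdi–Stein conjecture asserts that every Latin square of order $n$ has a partial transversal of size $n-1$, and a transversal if $n$ is odd. Montgomery [Mon23] proved the first assertion for large $n$. The corresponding threshold problem asks how many random cells are needed for such a partial transversal. We solve this problem for every Latin square.

**Theorem 1.1.** *With probability tending to $1$ as $n\to\infty$, uniformly over Latin squares $H$ of order $n$, the set $H_{\tau_1}$ contains a partial transversal of size $n-1$, and $\tau_{\rm C}=\tau_1$.*

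A finite group $\Gamma$ satisfies the *Hall–Paige condition* if the product of its elements lies in the commutator subgroup $\Gamma'$. Equivalently, its Sylow $2$-subgroups are trivial or non-cyclic. This condition is necessary for its multiplication table to have a transversal [HP55].

**Theorem 1.2.** *If $H$ is the multiplication table of a group of order $n$ satisfying the Hall–Paige condition, then $\mathbb P[\tau_{\rm T}=\tau_1]\to1$ as $n\to\infty$, uniformly over such groups.*

**Corollary 1.3.** *Keep each cell of a Latin square of order $n$ independently with probability $(\log n+x)/n$.*

1. *The probability that the kept cells contain a partial transversal of size $n-1$ tends to $1$ if $x\to\infty$, and to $0$ if $x\to-\infty$.*
2. *For the tables in Theorem 1.2 and fixed $x$, the probability that they contain a transversal tends to $\exp\{-3e^{-x}\}$.*

To our knowledge, even the order of magnitude of these thresholds had not been determined. The proofs use neither Montgomery's theorem nor the known existence of transversals in group tables.

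For the whole square, partial transversals of size $n-\sqrt n$ were found by Brouwer, de Vries and Wieringa [BVW78] and by Woolbright [Woo78]. Hatami and Shor [HS08] reduced the deficit to $O(\log^2n)$. Keevash, Pokrovskiy, Sudakov and Yepremyan [KPSY22] reduced it to $O(\log n/\log\log n)$, before Montgomery reached $1$. Best, Marbach, Stones and Wanless [BMSW17] studied covers and their relation to partial transversals. The survey [Mon24] gives further history.

For groups, the sufficiency of the Hall–Paige condition was proved by Wilcox, Evans and Bray [Wil09, Eva09, BCC+20], using the classification of finite simple groups. Eberhard, Manners and Mrazović [EMM22] counted the transversals asymptotically, and later did the same for quasirandom Latin squares [EMM23]. Müyesser and Pokrovskiy [MP25] proved a random Hall–Paige theorem. There the rows, columns and symbols are sampled, and every cell that they span is available.

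For complete hypergraphs, Johansson, Kahn and Vu [JKV08] found the order of the threshold for perfect matchings. Kahn [Kah23, Kah22] found the sharp threshold and the hitting time. Robust versions of extremal theorems, in the sense of Krivelevich, Lee and Sudakov [KLS14], are known for matchings in hosts of large minimum degree [KKK+24, PSSS22]. Viewed as a hypergraph, a Latin square has all codegrees at most one, and it may have algebraic obstructions to a perfect matching. These results therefore do not apply to it.

Several ingredients of our proof come from earlier work. Covering the low-degree vertices first is Kahn's reduction [Kah23], and we arrange the conditioning as León and Liu [LL26, Section 4] do. The principle that a count within $e^{o(n)}$ of its maximum leads to nearly uniform marginals is central to [JKV08, Kah23]. We implement it by a density increment instead of an entropy inequality. Our use of matrix concentration is modelled on the proof of the Alon–Roichman theorem in [LR04]. An operator of the kind in Lemma 3.4 appears in [EMM23].

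### Overview of the argument

A partial transversal is a matching in a $3$-partite $3$-graph. The nibble gives a matching that misses $o(n)$ vertices, even after a random set $L$ of linear size is removed. There are only $e^{o(n)}$ possible missed sets. Hence there is a single set $S$ such that $S\setminus L$ has a perfect matching for an $e^{-o(n)}$ proportion of the sets $L$. We call this structure a *reservoir*.

We modify the reservoir until its family of sets $L$ is almost closed under a local switching. If we then list the vertices of a random member in random order, each vertex is nearly uniform given the previous ones, until only two remain. Whatever algebraic structure the square has is visible only in these last two vertices, so we never need to identify it.

Finally, we couple the lists of three reservoirs so that their vertices form edges with each other and with the remaining uncovered vertices. One more edge covers three of the last six vertices.

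### Paper organisation

Section 2 sketches the proof, and Section 3 collects tools. Section 4 deduces the results above from a theorem about a random core. Section 5 fixes a vertex partition, Section 6 constructs the reservoirs, and Section 7 studies their conditional laws. Section 8 proves the core theorem, and Section 9 discusses what remains open.

## 2. Proof sketch

After covering the vertices of low degree, we are left with two sources of edges. One is a binomial random subhypergraph. The other is a private list of $\Theta(\log n)$ random edges at each vertex.

A *switching at $z$* replaces two vertices of $L$ that form an edge with $z$ by another such pair. Suppose that switchings at $z$ often leave the family of a reservoir. Then adding $z$ to the reservoir, with two of its random edges, has a good chance of multiplying the density of the family by a constant greater than one. The density starts at $e^{-o(n)}$, so this can happen only $o(n)$ times. We can add only vertices from a set reserved for this purpose. A matrix concentration argument transfers the resulting stability to switchings at all vertices (Lemma 5.1 and Proposition 6.2).

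Three switchings on four vertices make two of those vertices almost uniform. By stability, they hardly change the law of a random member of the family. Those two vertices were therefore almost uniform already, conditional on the vertices outside the four. Doob's inequality extends this to all earlier times at once (Lemma 7.1).

Uncovered vertices wait in a queue. At each step we propose a random edge, sometimes from the list of a queued vertex, and ask the reservoirs to supply its other vertices. Each reservoir follows its own conditional law exactly, and agrees with the proposal with probability close to one. A disagreement adds at most three vertices to the queue. The queue has negative drift, so it is likely to be empty when the reservoirs run out.

For a group, the last pair of each reservoir is essentially constrained only by its product in $\Gamma/\Gamma'$ (Lemma 7.2). The Hall–Paige condition makes the three constraints compatible, and two edges cover the last six vertices.

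## 3. Preliminaries

We identify $H$ with a $3$-graph on $V=V_1\cup V_2\cup V_3$, whose classes are the rows, columns and symbols and whose edges are the cells. Class indices are read modulo $3$. Vertices $u,v$ in different classes lie in a unique edge, and $u\circ v$ denotes its third vertex. We write edges as $(v_1,v_2,v_3)$ with $v_i\in V_i$. For a group table we invert the names of the symbols, so that each $V_i$ is a copy of $\Gamma$ and the edges are the solutions of $v_1v_2v_3=1$.

All asymptotic estimates are uniform in $H$, and *whp* means with probability $1-o(1)$. Logarithms are natural. Two laws are *$\varepsilon$-close* if their total variation distance $d_{\rm TV}$ is at most $\varepsilon$.

We use the Chernoff bounds and the following standard inequalities; see [JLR00, AS16].

- *McDiarmid's inequality.* If changing one of $N$ independent variables changes $Z$ by at most $c$, then $\mathbb P[|Z-\mathbb EZ|\ge ct]\le2e^{-2t^2/N}$.
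- *Harris's inequality.* An increasing event and a decreasing event determined by independent real variables are negatively correlated.
- *Doob's inequality.* A nonnegative submartingale $(Z_t)_{t\le N}$ satisfies $\mathbb P[\max_tZ_t\ge a]\le\mathbb EZ_N/a$.

We also need Pippenger's theorem, in its matching form, and the matrix Hoeffding inequality.

**Theorem 3.1** (Pippenger; see [AS16, Section 4.7]). *For all $C\ge1$ and $\varepsilon>0$ there are $\gamma>0$ and $D_0$ such that the following holds for $N\ge D\ge D_0$. Suppose that a $3$-graph on $N$ vertices has maximum degree at most $CD$ and codegrees at most $\gamma D$, and that all but $\gamma N$ of its degrees are $(1\pm\gamma)D$. Then it has a matching missing at most $\varepsilon N$ vertices.*

**Theorem 3.2** ([Tro12, Theorem 1.3]). *Let $X_1,\dots,X_n$ be independent random symmetric $d\times d$ matrices with $\mathbb EX_j=0$ and $\|X_j\|\le b$. Then $\mathbb P[\lambda_{\max}(\sum_jX_j)\ge t]\le d\exp\{-t^2/(8nb^2)\}$ for $t\ge0$.*

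The next fact is the usual maximal coupling.

**Fact 3.3.** *Let $\alpha,\pi$ be laws on a finite set, and let $v$ have law $\pi$. With probability $\min\{1,\alpha(v)/\pi(v)\}$, put $v'=v$. Otherwise sample $v'$ from the law proportional to $(\alpha-\pi)_+$. Then $v'$ has law $\alpha$, and $\mathbb P[v'\ne v]=d_{\rm TV}(\alpha,\pi)$.*

The last tool is needed only for Theorem 1.2.

**Lemma 3.4.** *Let $\Gamma$ be a group of order $n$, and let $h:\Gamma^2\to\mathbb R$. Let $\bar h(x,y)$ be the average of $h$ over the pairs whose product lies in $xy\Gamma'$. Then*
$$
\sum_{x,y,g\in\Gamma}\bigl(h(x,y)-h(gy,g^{-1}x)\bigr)^2\ge n\sum_{x,y\in\Gamma}\bigl(h(x,y)-\bar h(x,y)\bigr)^2 .
$$

*Proof.* Put $Ah(x,y):=\frac1n\sum_gh(gy,g^{-1}x)$. Each map $(x,y)\mapsto(gy,g^{-1}x)$ is an involution, so the left side equals $2n\langle h,h-Ah\rangle$.

As $\rho,\sigma$ range over the inequivalent irreducible unitary representations of $\Gamma$, the functions $\rho_{ij}(x)\sigma_{kl}(y)$ form an orthogonal basis. By Schur's orthogonality relations, $A$ sends such a function to $0$ if $\rho\ne\sigma$, and to $\rho_{il}(x)\rho_{kj}(y)/\dim\rho$ if $\rho=\sigma$. Thus $A$ fixes the functions $\chi(xy)$ with $\chi$ one-dimensional, and has norm at most $1/2$ on their orthogonal complement. The projection of $h$ onto their span is $\bar h$. Hence $\langle h,h-Ah\rangle\ge\frac12\|h-\bar h\|^2$. ∎

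## 4. Proof of the main results from the core theorem

Put $k:=\lfloor(\log n)/600\rfloor$ and $p:=k/n$. Given $P\subseteq V$, let $E_v$ be the set of edges through $v$ whose other two vertices lie in $P$.

**Assumption 4.1** (Random core).

1. The set $Y$ is the vertex set of a fixed matching of $H$, and $|Y|\le3n^{399/400}$.
2. The hypergraph $G$ contains each edge of $H-Y$ independently with probability $p$.
3. Each $v\in V\setminus Y$ has a *list* of $k$ uniformly random edges of $E_v$ avoiding $Y$. All list entries are independent of each other and of $G$.

Write $G^+$ for the union of $G$ and the lists.

**Theorem 4.2** (Core theorem). *For every fixed $\delta>0$ there is a set $P\subseteq V$, with $|E_v|=(1+o(1))n/16$ for all $v$, such that under Assumption 4.1 the following hold with probability at least $1-\delta-o(1)$, uniformly in $Y$.*

1. *$G^+$ contains a matching that covers all but three vertices of $V\setminus Y$, and an edge containing two of these three vertices.*
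2. *If $H$ is the table of a group satisfying the Hall–Paige condition, then $G^+$ contains a matching covering $V\setminus Y$.*

*Proof of Theorems 1.1 and 1.2 assuming Theorem 4.2.* Fix $\delta>0$ and take $P$ from Theorem 4.2. Give each edge an independent Poisson process of *arrivals* of rate $1/n$, and give each arrival an independent uniform label in $\{0,1,2,3\}$. Let $H(t)$ be the set of edges with an arrival by time $t$. Let $t_*$ be the first time at which $H(t)$ has no isolated vertex. Then $H(t_*)$ has the law of $H_{\tau_1}$. Put $t_-:=\log n-\log\log n$ and $t_+:=2\log n$.

A vertex $v\in V_i$ *owns* the arrivals with label $i$ on edges of $E_v$ up to time $t_-$. Their numbers $D_v$ are independent Poisson variables of mean $(1+o(1))(\log n)/64$. Define
$$
B:=\{v:D_v<2k\},\qquad B_0:=\{v:d_{H(t_-)}(v)\le1200\}.
$$
The Chernoff bound gives $\mathbb P[v\in B]\le n^{-1/300}$. Call distinct vertices *close* if they lie in equal or intersecting edges of $H(t_+)$.

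**Claim 4.3.** *Whp, the following hold.*

1. *We have $t_-\le t_*\le t_+$ and $|B|\le n^{399/400}$, and no edge has three arrivals by time $t_+$.*
2. *No two vertices of $B_0$ are close.*
3. *Every vertex is close to fewer than $400$ vertices of $B$.*

*Proof.* The rows are isolated in $H(t_-)$ independently, each with probability $(\log n)/n$. So $t_*\ge t_-$ whp. The rest of (1) follows from first moments.

Let $\Delta$ be the maximum degree of $H(t_+)$. Each vertex is close to at most $9\Delta^2$ others, and every fixed moment of $\Delta$ is $n^{o(1)}$. Closeness is increasing in the arrivals, while membership of $B$ or $B_0$ is decreasing. Two vertices share at most one edge, so both lie in $B_0$ with probability at most $n^{-2+o(1)}$. By Harris's inequality, (2) fails with probability at most $3n\,\mathbb E[9\Delta^2]\,n^{-2+o(1)}=o(1)$. Similarly, (3) fails with probability at most $3n\,\mathbb E[(9\Delta^2)^{400}]\,n^{-4/3}=o(1)$. ∎

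Expose all the numbers $D_v$ and all arrivals on edges meeting $B$. This determines the first time $t'\ge t_-$ at which no vertex of $B$ is isolated. If possible, choose by a fixed rule a matching $M_0\subseteq H(t')$ that covers $B$ and whose edges all meet $B$. Put $Y:=V(M_0)$, and expose all arrivals on edges meeting $Y$. Call the exposure *good* if $M_0$ exists, $|Y|\le3n^{399/400}$, and every $v\notin Y$ owns at least $k$ arrivals on $H-Y$.

**Claim 4.4.** *If the conclusions of Claim 4.3 hold, then the exposure is good.*

*Proof.* We have $t'\le t_*\le t_+$. Let $M\subseteq H(t_+)$ be a matching whose edges all meet $B$, and let $v\notin V(M)$. By Claim 4.3(3) and the codegree bound,
$$
\text{fewer than $1200$ edges of $H(t_+)$ through $v$ meet $V(M)$.}\tag{4.1}
$$
Choose an edge of $H(t')$ at each vertex of $B\cap B_0$. These edges are disjoint by Claim 4.3(2). By (4.1), the rest of $B$ can be covered greedily, so $M_0$ exists. Also $|Y|\le3|B|$. By (4.1) again, each $v\notin Y$ owns at least $2k-2400\ge k$ arrivals on $H-Y$. ∎

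Condition on a good exposure. The only information that it gives about arrivals on $H-Y$ is how many of them each vertex owns. The edges of the arrivals owned by $v$ are therefore independent and uniform among the edges of $E_v$ avoiding $Y$, and we take the first $k$ as its list. Independently, each edge of $H-Y$ has an arrival with label $0$ by time $t_-$ with probability $1-e^{-t_-/(4n)}\ge p$. We may thus realise Assumption 4.1 with $G^+\subseteq H(t_-)$.

Whenever $t_*\ge t_-$, we have $M_0\cup G^+\subseteq H(t_*)$. So, with probability at least $1-\delta-o(1)$, the hypergraph $H(t_*)$ contains a matching of size $n-1$ and an edge through two of the three missed vertices. Adding any edge of $H(t_*)$ through the third gives a cover of size at most $n+1$. In the group case, Theorem 4.2(2) gives a transversal. Since $\delta$ was arbitrary, both theorems follow. ∎

*Proof of Corollary 1.3.* Ordering the cells by independent uniform labels realises the kept set as some $H_t$, and $t\ge\tau_1$ exactly when no line is missed. If $x\to\infty$, then whp no line is missed. If $x\to-\infty$, then whp at least two rows are missed. Two lines share at most one cell, so for fixed $x$ the $j$th factorial moment of the number of missed lines tends to $(3e^{-x})^j$. This number is therefore asymptotically Poisson with mean $3e^{-x}$. Now apply Theorems 1.1 and 1.2. ∎

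## 5. A partition of the vertex set

From now on, $\theta>0$ is a sufficiently small constant, $\eta:=\theta^{1/3}$ and $m:=\lfloor\theta n\rfloor$. Terms $o(\cdot)$ may depend on $\theta$, but the constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute.

We will split each $V_i$ into four *parts* $P_i,Q_i,R_i,W_i$. Write $P:=P_1\cup P_2\cup P_3$, and define $Q$ and $W$ likewise. For $z\in V_{i+2}$, let
$$
\Lambda_z:=\{(a,b)\in P_i\times Q_{i+1}:a\circ b=z\}.
$$
Its pairs, which we also regard as sets, are disjoint. For $v\in V_i$, let $N_v$ be the set of edges $(v_1,v_2,v_3)$ inside $P$ such that $v\circ v_j\notin P$ for both $j\ne i$.

Let $\mathcal L^i_s$ be the family of sets consisting of $s$ vertices of $P_i$ and $s$ vertices of $Q_{i+1}$. For $L\in\mathcal L_s^i$, let $d_z(L)$ count the pairs of $\Lambda_z$ inside $L$. Call $L$ *regular* if $d_z(L)=(1\pm\theta)\theta^2n$ for every $z\in V_{i+2}$.

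The *boundary at $z$* of a family $\mathcal F\subseteq\mathcal L_s^i$ is
$$
\partial_z\mathcal F:=\sum_{L\in\mathcal F}\ \sum_{e\in\Lambda_z,\ e\subseteq L}\frac{|\{e'\in\Lambda_z:(L\setminus e)\cup e'\notin\mathcal F\}|}{|\Lambda_z|}.
$$
For $K\in\mathcal L^i_{s-1}$, let $u_z(K)$ be the proportion of $e\in\Lambda_z$ with $K\cup e\in\mathcal F$. Grouping terms by $K=L\setminus e$ gives
$$
|\Lambda_z|\sum_Ku_z(K)=\sum_{L\in\mathcal F}d_z(L),\qquad
|\Lambda_z|\sum_Ku_z(K)\bigl(1-u_z(K)\bigr)=\partial_z\mathcal F.\tag{5.1}
$$

**Lemma 5.1.** *There is a partition with the following properties for every $i$.*

- **(P1)** *Up to $o(n)$, the parts $P_i,Q_i,R_i,W_i$ have sizes $n/4$, $n/4$, $(1/4-\theta)n$, $(1/4+\theta)n$. For all parts $A\subseteq V_{i+1}$ and $A'\subseteq V_{i+2}$, every $v\in V_i$ lies in $|A||A'|/n+o(n)$ edges meeting both.*
- **(P2)** *For all $y,z,z'\in V_{i+2}$, at least $(1-o(1))n/256$ pairs $(a,b)\in\Lambda_y$ satisfy $z\circ a\in Q$ and $z'\circ b\in P$.*
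- **(P3)** *Let $v\in V_i$. Every $u\in P_i\setminus\{v\}$ has degree $(1+o(1))9n/256$ in $N_v$. For $j\ne i$, every $u\in P_j$ with $v\circ u\notin P$ has degree $(1+o(1))3n/64$ in $N_v$.*
- **(P4)** *For all $z_1,z_2,z_3$ with $z_j\in V_{j+2}$, there are $(4^{-6}+o(1))n^2$ edges $(v_1,v_2,v_3)$ inside $P$ with $z_j\circ v_j\in Q$ for every $j$.*
- **(P5)** *If $H$ is the table of $\Gamma$, and $C_1,C_2,C_3$ are cosets of $\Gamma'$ with $C_1C_2C_3=\Gamma'$, then there are $(4^{-6}+o(1))n^2|\Gamma'|^2$ pairs of edges $(v_1,v_2,v_3)$ inside $P$ and $(w_1,w_2,w_3)$ inside $Q$ with $v_jw_{j+1}\in C_j$ for every $j$.*
- **(P6)** *For $1\le s\le m$, every family $\mathcal F\subseteq\mathcal L^i_s$ of regular sets satisfies*
$$
\frac14\sum_{z\in V_{i+2}}\partial_z\mathcal F\le\sum_{z\in W_{i+2}}\partial_z\mathcal F+\eta\theta^2n^2|\mathcal F|.
$$

*Proof.* Place each vertex of $V_i$ independently in $P_i,Q_i,R_i,W_i$ with probabilities $1/4$, $1/4$, $1/4-\theta$, $1/4+\theta$. We first check that the counts in (P1)–(P5) have the required expectations. This is immediate for (P1).

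In (P2), the four vertices $a,b,z\circ a,z'\circ b$ are distinct unless $y\in\{z,z'\}$. In that case a condition is repeated, which only increases the expectation.

In (P3), we count the edges through $u$ that satisfy the conditions imposed on their other two vertices. For $u\in V_i\setminus\{v\}$ these conditions involve four distinct vertices, and for $u\in V_j$ they involve three.

In (P4), the six vertices involved are distinct unless the edge contains some $z_j$.

For (P5), first ignore the parts. An edge $(v_1,v_2,v_3)$ has exactly $|\Gamma'|^2$ partners $(w_1,w_2,w_3)$, since two of the coset conditions imply the third. The same holds with the roles reversed. A coincidence $w_{j+1}=v_{j+1}$ requires $v_jv_{j+1}\in C_j$, so it occurs in only $n|\Gamma'|^2$ of these pairs of edges.

Moving one vertex changes the counts in (P1)–(P3) by $O(1)$, those in (P4) by $O(n)$, and those in (P5) by $O(n|\Gamma'|^2)$. There are $O(n^3)$ counts. McDiarmid's inequality with $t=n^{2/3}$ shows that (P1)–(P5) hold whp.

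For (P6), fix $i$ and $s$, and condition on the partition of $V_i\cup V_{i+1}$. Let $f$ be a real function on the regular sets of $\mathcal L_s^i$, extended by zero to all other sets. Define a symmetric matrix $A_z$ by
$$
\langle f,A_zf\rangle=\sum_{K\in\mathcal L^i_{s-1}}\ \sum_{e\in\Lambda_z}\Bigl(f(K\cup e)-\frac1{|\Lambda_z|}\sum_{e'\in\Lambda_z}f(K\cup e')\Bigr)^2 .
$$
This form is nonnegative and at most $\sum_Ld_z(L)f(L)^2$, so $\|A_z\|\le2\theta^2n$. By (5.1), its value at $\mathbf 1_{\mathcal F}$ is $\partial_z\mathcal F$.

The matrices $(1/4+\theta-\mathbf 1_{z\in W})A_z$, for $z\in V_{i+2}$, are independent and have mean zero. Their dimension is at most $\binom nm^2\le(e/\theta)^{2\theta n}$. By Theorem 3.2, their sum has an eigenvalue exceeding $\eta\theta^2n^2$ with probability at most
$$
(e/\theta)^{2\theta n}\exp\{-\eta^2n/32\}.
$$
Since $\eta^2=\theta^{2/3}$ and $\theta$ is small, this is exponentially small. A union bound over $i$ and $s$ proves (P6). ∎

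Fix this partition. Its set $P$ is the one used in Theorem 4.2. By (P1), all the sets $E_v$ and $\Lambda_z$ have size $(1+o(1))n/16$.

## 6. Stable reservoirs

We now work under Assumption 4.1.

**Definition 6.1.** A *reservoir of type $i$ and size $s$* is a pair $(S,\mathcal F)$, where $S\subseteq V\setminus Y$ and $\mathcal F\subseteq\mathcal L^i_s$ is a nonempty family of regular subsets of $S$, such that $G[S\setminus L]$ has a perfect matching for every $L\in\mathcal F$. Its *density* is $|\mathcal F|/|\mathcal L_s^i|$. It is *stable* if
$$
\sum_{z\in V_{i+2}}\partial_z\mathcal F\le8\eta s^2|\mathcal F|.
$$

**Proposition 6.2.** *Whp we can find stable reservoirs $(S_i,\mathcal F_i)$ of type $i$ and size $s_i=m-o(n)$, for $i=1,2,3$, and a matching $M_W\subseteq G$, such that $S_1,S_2,S_3,V(M_W)$ are disjoint and cover all but $o(n)$ vertices. The construction does not use the lists, and examines only edges with at most one vertex in each of $P$ and $Q$.*

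*Proof.* Fix $i$. A uniform member of $\mathcal L^i_s$ can be generated by selecting vertices independently and conditioning on the two sizes. With the natural selection probabilities, the conditioning event has probability at least $(n+1)^{-2}$. Before conditioning, $d_z(L)$ is binomial, with mean $(1+o(1))\theta^2n$ when $s=m-o(n)$. So there is $\gamma=\gamma(\theta)>0$ such that, for these $s$,
$$
\text{the proportion of irregular sets in $\mathcal L^i_s$ is at most $e^{-\gamma n}$.}\tag{6.1}
$$

**Claim 6.3.** *Whp there is a reservoir of type $i$, size $m$ and density $e^{-o(n)}$ inside $U:=(P_i\cup Q_{i+1}\cup R_{i+2})\setminus Y$.*

*Proof.* Choose $L$ uniformly among the members of $\mathcal L^i_m$ that avoid $Y$. These form an $e^{-o(n)}$ proportion of $\mathcal L_m^i$. By (P1) and the same binomial comparison, whp every degree in $H[U\setminus L]$ is $(1+o(1))(1/4-\theta)^2n$.

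Consequently, whp $G[U\setminus L]$ has maximum degree $O(k)$, and all but $o(n)$ of its degrees are $(1+o(1))(1/4-\theta)^2k$. Theorem 3.1 gives a matching that misses a set $Z(L)\subseteq U\setminus L$ of size $o(n)$.

By Markov's inequality, whp $G$ is such that this holds for at least half of the choices of $L$. There are $e^{o(n)}$ possible sets $Z(L)$, so one set $Z$ occurs for an $e^{-o(n)}$ proportion of them. Take $S:=U\setminus Z$, and let $\mathcal F$ consist of the regular sets $L$ with $Z(L)=Z$. The density bound follows from (6.1). ∎

Choose $\xi=o(1)$, with $\xi n\to\infty$, so that this density is at least $e^{-\xi n}$. We repeat the following *trial* for as long as possible, but at most $\sqrt\xi\,n$ times.

Choose a previously untried $z\in W_{i+2}\setminus Y$ with
$$
\partial_z\mathcal F\ge\eta\theta^2n|\mathcal F|.\tag{6.2}
$$
Examine which edges $e\cup\{z\}$, with $e\in\Lambda_z$, belong to $G$. If at least two do, choose two of the corresponding pairs $e_1,e_2$ uniformly, and put
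$$
\mathcal F':=\{K\in\mathcal L^i_{s-1}:K\cup e_1\in\mathcal F\text{ or }K\cup e_2\in\mathcal F\}.
$$
For $K\in\mathcal F'$, the set $(S\cup\{z\})\setminus K$ has a perfect matching: add $e_j\cup\{z\}$ to one of $S\setminus(K\cup e_j)$. The trial *succeeds* if the regular members of $\mathcal F'$ have density at least $1+\eta/4$ times that of $\mathcal F$. In that case they replace $\mathcal F$, and we add $z$ to $S$. Otherwise the reservoir is unchanged.

**Claim 6.4.** *Given the past, each trial succeeds with probability at least $\eta\theta^2/5$.*

*Proof.* With probability $1-o(1)$ at least two edges are found. Given this, $e_1,e_2$ are uniform distinct pairs of $\Lambda_z$ avoiding $Y$. Members of $\mathcal F$ avoid $Y$, so
$$
\mathbb P[K\in\mathcal F']\ge1-(1-u_z(K))^2=u_z(K)+u_z(K)(1-u_z(K)).
$$
By (5.1), regularity and (6.2), we obtain $\mathbb E|\mathcal F'|\ge(1-\theta+\eta-o(1))16\theta^2|\mathcal F|$. On the other hand,
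$$
\frac{|\mathcal L^i_{s-1}|}{|\mathcal L^i_s|}=\frac{s^2}{(|P_i|-s+1)(|Q_{i+1}|-s+1)}=(1+o(1))\frac{16\theta^2}{(1-4\theta)^2}.
$$
Let $r$ be the ratio of the density of $\mathcal F'$ to that of $\mathcal F$. Since $\theta=\eta^3$ is small, $\mathbb Er\ge1+3\eta/4$. Since $|\mathcal F'|\le2|\mathcal F|$, we always have $r\le\theta^{-2}$. Hence $\mathbb P[r\ge1+\eta/2]\ge\eta\theta^2/4$. By (6.1), deleting the irregular sets lowers this ratio by at most $e^{(\xi-\gamma)n}=o(1)$. ∎

Densities are at most $1$, so there are at most $\xi n/\log(1+\eta/4)=o(\sqrt\xi\,n)$ successes. By Claim 6.4, whp the procedure therefore stops because no untried vertex of $W_{i+2}\setminus Y$ satisfies (6.2). The $o(n)$ vertices that were tried or lie in $Y$ satisfy $\partial_z\mathcal F\le2\theta^2n|\mathcal F|$, by regularity. Thus
$$
\sum_{z\in W_{i+2}}\partial_z\mathcal F\le\tfrac12\eta\theta^2n^2|\mathcal F|.
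$$
Now (P6) bounds the sum over $V_{i+2}$ by $6\eta\theta^2n^2|\mathcal F|\le8\eta s^2|\mathcal F|$. The reservoir is stable.

Carry this out for $i=1,2,3$. The three constructions use disjoint parts, and only $o(n)$ vertices of $W$. Let $W'$ be the set of unused vertices of $W\setminus Y$. By (P1), all degrees in $H[W']$ are $(1+o(1))(1/4+\theta)^2n$, and none of its edges has been examined. Theorem 3.1, applied to $G[W']$, gives $M_W$ whp. ∎

## 7. Conditional laws in a stable reservoir

Fix a stable reservoir $(S,\mathcal F)$ of type $i$ and size $s$. Let $\vec{\mathcal F}\subseteq P_i^s\times Q_{i+1}^s$ consist of the sequences $(a_1,\dots,a_s,b_1,\dots,b_s)$ whose set of entries belongs to $\mathcal F$. Let $\mu$ be the uniform law on $\vec{\mathcal F}$. We read a sequence in the *release order*
$$
b_s,\dots,b_3,\quad a_s,\dots,a_3,\quad(a_2,b_2),\quad(a_1,b_1),
$$
and write $\omega$ for its first $2s-4$ terms.

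An initial segment of $\omega$ is *smooth* if, conditional on that segment, $(a_2,b_2)$ is $\sqrt\eta$-close to uniform on $P_i\times Q_{i+1}$. The law $\mu$ is invariant under permuting the $a_j$ and under permuting the $b_j$. Hence, conditional on a smooth segment, the next term in the release order is also $\sqrt\eta$-close to uniform.

Given $\omega,a_2,b_2$, a pair $(a,b)$ is *feasible* if using it as $(a_1,b_1)$ gives a member of $\vec{\mathcal F}$.

**Lemma 7.1.** *The following hold under $\mu$.*

1. *With probability at least $1-25\sqrt\eta$, every initial segment of $\omega$ is smooth.*
2. *With probability at least $1-8\sqrt\eta$, at most $\sqrt\eta\,n$ pairs of $\Lambda_{a_1\circ b_1}$ are infeasible.*

*Proof.* Let $\Pi_{jl}$ be the Markov kernel on $P_i^s\times Q_{i+1}^s$ that replaces $(a_j,b_l)$ by a uniform pair of $\Lambda_{a_j\circ b_l}$. Started from $\mu$, it leaves $\vec{\mathcal F}$ with probability
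$$
\frac1{s^2|\mathcal F|}\sum_z\partial_z\mathcal F\le8\eta.\tag{7.1}
$$
Taking $j=l=1$ and applying Markov's inequality proves (2).

The kernel is symmetric, so $\mu\Pi_{jl}$ gives each point mass at most $1/|\vec{\mathcal F}|$. It can therefore exceed $\mu$ only outside $\vec{\mathcal F}$, and (7.1) gives $d_{\rm TV}(\mu\Pi_{jl},\mu)\le8\eta$. Kernels do not increase total variation distance, so $\mu\Pi_{21}\Pi_{12}\Pi_{22}$ is $24\eta$-close to $\mu$.

Apply these three kernels to any fixed sequence, and let $z$ and $z'$ be the initial values of $a_2\circ b_1$ and $a_1\circ b_2$. After the first two kernels, $a_2$ and $b_2$ are independent and uniform on
$$
\{a\in P_i:z\circ a\in Q\}\qquad\text{and}\qquad\{b\in Q_{i+1}:z'\circ b\in P\},
$$
respectively. Both sets have size $(1+o(1))n/16$. By (P2), the vertex $a_2\circ b_2$ takes each value with probability at least $(1-o(1))/n$. After the third kernel, $(a_2,b_2)$ takes each value with probability at least $(1-o(1))16/n^2$, so it is $o(1)$-close to uniform.

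None of the kernels changes $\omega$. Thus, under $\mu$, the law of $(\omega,a_2,b_2)$ is $25\eta$-close to the product of the law of $\omega$ and the uniform law.

Let $Z_t$ be the distance from uniform of the law of $(a_2,b_2)$ conditional on the first $t$ terms of $\omega$. By convexity, $(Z_t)$ is a submartingale, and we have shown that $\mathbb EZ_{2s-4}\le25\eta$. Doob's inequality proves (1). ∎

For a group, the last pair has more freedom.

**Lemma 7.2.** *Suppose that $H$ is the table of $\Gamma$. With $\mu$-probability $1-O(\sqrt\eta)$, at most $\sqrt\eta\,n|\Gamma'|$ of the pairs $(a,b)\in P_i\times Q_{i+1}$ with $ab\in a_1b_1\Gamma'$ are infeasible.*

*Proof.* Let $\varphi$ be the indicator of $\vec{\mathcal F}$, and use the $\ell^2$ norm for counting measure. Each $\Pi_{jl}$ is an orthogonal projection, so (7.1) gives
$$
\|\varphi-\Pi_{jl}\varphi\|^2=\langle\varphi,\varphi-\Pi_{jl}\varphi\rangle\le8\eta\|\varphi\|^2.
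$$
Hence $f:=\Pi_{11}\Pi_{22}\varphi$ satisfies $\|\varphi-f\|^2=O(\eta)\|\varphi\|^2$. The function $f$ has the form $f_\omega(a_1b_1,a_2b_2)$. Since $\varphi$ is unchanged by exchanging $b_1$ and $b_2$, the function $f^*:=f_\omega(a_1b_2,a_2b_1)$ is equally close to $\varphi$. Therefore $\|f-f^*\|^2=O(\eta)\|\varphi\|^2$.

Put $x:=a_1b_1$, $y:=a_2b_2$ and $g:=a_1a_2^{-1}$. Then $a_1b_2=gy$ and $a_2b_1=g^{-1}x$. The quadruples $(a_1,b_1,a_2,b_2)$ with given $x,y,g$ correspond to the pairs $(a_1,b_2)\in P_i\times Q_{i+1}$ with product $gy$ such that $a_1^{-1}x\in Q_{i+1}$ and $yb_2^{-1}\in P_i$. By (P2), there are at least $n/300$ of them. Lemma 3.4 now gives
$$
\|f-f^*\|^2\ge\frac{n^2}{300}\sum_\omega\sum_{x,y}\bigl(f_\omega(x,y)-\bar f_\omega(x,y)\bigr)^2\ge\frac1{300}\|f-\bar f\|^2,
$$
where $\bar f:=\bar f_\omega(a_1b_1,a_2b_2)$. The last inequality holds because each $(x,y)$ arises from at most $n^2$ quadruples. Hence $\|\varphi-\bar f\|^2=O(\eta)\|\varphi\|^2$.

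Let $\Pi$ be the orthogonal projection that averages $(a_1,b_1)$ over the pairs of $P_i\times Q_{i+1}$ with product in $a_1b_1\Gamma'$. It fixes $\bar f$, so
$$
\langle\varphi,\varphi-\Pi\varphi\rangle=\|\varphi-\Pi\varphi\|^2\le\|\varphi-\bar f\|^2=O(\eta)\|\varphi\|^2.
$$
This says that the expected proportion of infeasible pairs among those in the statement is $O(\eta)$. There are at most $n|\Gamma'|$ such pairs, and Markov's inequality completes the proof. ∎

## 8. Emptying the reservoirs

*Proof of Theorem 4.2.* Condition on an outcome of Proposition 6.2. We build a matching $M\subseteq G^+$, initially $M_W$. We also maintain a *queue* $X$, initially the set of $o(n)$ vertices outside $Y\cup S_1\cup S_2\cup S_3\cup V(M_W)$. Let $\mu_i$ be the law from Section 7 for reservoir $i$. Each reservoir will release the terms of a sequence one at a time, in the release order. We use three operations.

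*Drawing an edge.* To draw from a set $N$ of $\Omega(n^2)$ edges inside $P$ or inside $Q$, examine its previously unexamined edges avoiding $Y$ in a uniformly random order, until one belongs to $G$. Provided that $o(n^2)$ edges have been examined, an edge is found with probability $1-e^{-\Omega(n)}$, and it is $o(1)$-close to uniform on $N$.

*Proposing a term.* Suppose that a step proposes a random term to reservoir $i$. Let $\pi$ be the law of the proposal, given the history before the step and given that this reservoir receives a proposal. Let $\alpha$ be the $\mu_i$-conditional law of its next term, given the terms it has released. The reservoir releases the term supplied by Fact 3.3.

*Offering an edge.* To offer an edge, we propose two or three of its vertices to the corresponding reservoirs, as specified below. The step *succeeds* if every released vertex equals the proposed one. We then add the edge to $M$ and remove its queued vertex, if any, from $X$. Otherwise the step *fails*, and all vertices released in it join $X$.

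The process has three phases.

**Phase 1.** Repeat the following $\min_is_i-2$ times: draw an edge from $H[Q]$ and offer it, proposing its vertex in $Q_{i+1}$ to reservoir $i$. Afterwards, release the $o(n)$ remaining terms $b_j$ with $j\ge3$ according to their conditional laws, and put them in $X$.

**Phase 2.** Let $h_i$ be the number of unreleased terms $a_j$ of reservoir $i$. The number
$$
\ell:=h_i+|X\cap V_i|
$$
does not depend on $i$. Indeed, complete the three sequences arbitrarily to members of the $\vec{\mathcal F}_i$. Then $V$ is partitioned into edges, the queue and the unreleased vertices, and exactly $h_i+2$ unreleased vertices lie in $V_i$.

While $\ell\ge3$, take the following step.

- If $X=\varnothing$, draw an edge from $H[P]$ and offer it, proposing its vertex in $P_j$ to reservoir $j$ for every $j$.
- Otherwise choose $v\in X$. With probability $1/4$, offer the next unused edge of the list of $v$, proposing its other two vertices. With probability $3/4$, draw an edge from $N_v$ and offer it, proposing all three vertices.

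A success decreases $\ell$ by one, and a failure leaves it unchanged.

**Phase 3.** Draw an edge $(v_1,v_2,v_3)$ from $H[P]$ and an edge $(w_1,w_2,w_3)$ from $H[Q]$. Propose $(v_i,w_{i+1})$ as the term $(a_2,b_2)$ of reservoir $i$. If all three released pairs equal the proposals, add both edges to $M$.

We abort the process as soon as one of the following occurs.

- **(A1)** A released initial segment of some $\omega$ is not smooth.
- **(A2)** A draw finds no edge, or at the end of a step the draws have examined more than $n^2/\sqrt{\log n}$ edges in total.
- **(A3)** Phase 1 ends with $|X|>m/100$.
- **(A4)** All $k$ edges in some list have been offered and have failed.
- **(A5)** Some state of Phase 2, including the last, has $|X|\ge\max\{1,\ell-2\}$.
- **(A6)** A released pair in Phase 3 differs from the proposal.

Because of (A5), each step of Phase 2 starts with $h_i\ge3$ for every $i$, so it is well defined. If the process is not aborted, Phase 2 ends with $X=\varnothing$ and $h_1=h_2=h_3=2$.

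When the process ends or is aborted, complete each sequence by sampling from its conditional law. By Fact 3.3, each term has the $\mu_i$-conditional law given the earlier terms of its own sequence. Therefore
$$
\text{the completed sequence of reservoir $i$ has law $\mu_i$.}\tag{8.1}
$$
The three sequences need not be independent, and we will only take union bounds over them. Put $\varepsilon:=4\sqrt\eta$.

**Claim 8.1.** *Given the history, the probability that some released term differs from its proposal in a given step is at most $\varepsilon$.*

*Proof.* By (A1), each law $\alpha$ is $\sqrt\eta$-close to uniform. By Fact 3.3, it suffices to show that each law $\pi$ is $o(1)$-close to uniform. For draws from $H[P]$ and $H[Q]$, this follows from (P1) and (A2).

Consider a step with a chosen vertex $v\in X\cap V_i$. Reservoir $i$ receives a proposal only when we draw from $N_v$, and this proposal is $o(1)$-close to uniform by (P3).

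For $j\ne i$, put $J:=\{u\in P_j:v\circ u\in P\}$. Then $|J|=|E_v|=(1/4+o(1))|P_j|$. A list edge proposes a vertex that is $o(1)$-close to uniform on $J$. By (P3), an edge drawn from $N_v$ proposes one that is $o(1)$-close to uniform on $P_j\setminus J$. The mixture with weights $1/4$ and $3/4$ is $o(1)$-close to uniform on $P_j$. ∎

**Claim 8.2.** *The process is aborted with probability $O(\sqrt\eta)+o(1)$.*

*Proof.* By (8.1) and Lemma 7.1(1), the event (A1) has probability at most $75\sqrt\eta$.

Every step releases at least two vertices, so there are $O(n)$ draws. Each examines at most $1/p$ edges in expectation. The expected total is $O(n^2/\log n)$, so (A2) has probability $o(1)$.

By Claim 8.1 and the Chernoff bound, whp Phase 1 has at most $2\varepsilon m$ failures. It then ends with $|X|\le6\varepsilon m+o(n)\le m/100$. So (A3) has probability $o(1)$. The same claim bounds the probability of (A6) by $\varepsilon$.

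Given the history and the decision to use a list, a step fails with probability at most $4\varepsilon$. Hence (A4) has probability at most $3n(4\varepsilon)^k$, which is $o(1)$ when $\theta$ is small.

For (A5), put $\beta:=21/20$ and define
$$
\psi:=\begin{cases}2^{|X|}\beta^{-\ell}&\text{if }X\ne\varnothing,\\0&\text{if }X=\varnothing.\end{cases}
$$
Suppose that $X\neq\varnothing$. A successful list step has probability at least $1/4-\varepsilon$, and multiplies $\psi$ by at most $\beta/2$. Any other success multiplies $\psi$ by $\beta$, and a failure multiplies it by at most $8$. The expected factor is therefore at most
$$
\beta\Bigl(1-\frac{1/4-\varepsilon}2\Bigr)+8\varepsilon\le1.
$$
A step starting with $X=\varnothing$ increases $\psi$ by at most $8\varepsilon\beta^{-\ell}$ in expectation. There is at most one such step for each value of $\ell$, because after a failure the queue stays nonempty until $\ell$ decreases.

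At the start of Phase 2, we have $\psi\le2^{m/100}\beta^{-m+o(n)}=o(1)$. The expected value of $\psi$ when this phase stops is thus at most
$$
o(1)+8\varepsilon\sum_{\ell\ge0}\beta^{-\ell}=168\varepsilon+o(1).
$$
In a state satisfying (A5), we have $\psi\ge2^{|X|}\beta^{-|X|-2}\ge1$. Markov's inequality bounds the probability of (A5) by $168\varepsilon+o(1)$. ∎

Suppose that the process is not aborted. Then $M$ covers the initial queue and every vertex released in the three phases. Choose any feasible pair for each reservoir, and let $L_i\in\mathcal F_i$ be the resulting sets. Adding perfect matchings of the $G[S_i\setminus L_i]$ shows that
$$
\text{$M$ extends to a matching covering exactly the vertices of $V\setminus Y$ outside the three pairs.}\tag{8.2}
$$
Among the edges with at least two vertices in $P$ or at least two in $Q$, only $o(n^2)$ have been examined. Given the history, the others that avoid $Y$ belong to $G$ independently with probability $p$.

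We first prove Theorem 4.2(1). Let $z_i\in V_{i+2}$ be the value of $a_1\circ b_1$ in the completed sequence of reservoir $i$. By (8.1) and Lemma 7.1(2), outside an event of probability at most $24\sqrt\eta$, each $\Lambda_{z_i}$ has at most $\sqrt\eta\,n$ infeasible pairs. By (P4), there are then at least
$$
(4^{-6}-3\sqrt\eta-o(1))n^2=\Omega(n^2)
$$
edges $e=(v_1,v_2,v_3)$ inside $P$ for which all three pairs $(v_i,z_i\circ v_i)$ are feasible.

For each such $e$, let $e^*$ be the edge through the vertices $z_1\circ v_1\in Q_2$ and $z_2\circ v_2\in Q_3$. The map $e\mapsto e^*$ is injective. Discard the $o(n^2)$ choices for which $e$ or $e^*$ meets $Y$ or has been examined. There remain $\Omega(n^2)$ pairs $\{e,e^*\}$, no two of which have an edge in common. Since $p^2n^2\to\infty$, whp both edges of some pair belong to $G$. Adding $e$ to the matching in (8.2) leaves only the three vertices $z_i\circ v_i$, and $e^*$ contains two of them.

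We next prove Theorem 4.2(2). Let $C_i$ be the coset $a_1b_1\Gamma'$ in the completed sequence of reservoir $i$. By (8.2) and Assumption 4.1(1), the set $V$ is partitioned into edges of $H$ and these three last pairs. In $\Gamma/\Gamma'$, every edge has trivial product, and so does $V$, by the Hall–Paige condition. Hence $C_1C_2C_3=\Gamma'$.

By (8.1) and Lemma 7.2, outside an event of probability $O(\sqrt\eta)$, each reservoir $i$ has at most $\sqrt\eta\,n|\Gamma'|$ infeasible pairs with product in $C_i$. A given pair occurs as $(v_i,w_{i+1})$ in at most $n|\Gamma'|$ of the pairs of edges counted in (P5). Thus at least
$$
(4^{-6}-3\sqrt\eta-o(1))n^2|\Gamma'|^2
$$
of those pairs of edges have all three pairs $(v_i,w_{i+1})$ feasible. In particular, they avoid $Y$.

Each edge belongs to at most $|\Gamma'|^2$ of them. After discarding those that contain an examined edge, we can therefore greedily select $\Omega(n^2)$ of them with no edge in common. Whp both edges of some selected pair belong to $G$. They complete the matching in (8.2).

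The total failure probability is $O(\sqrt\eta)+o(1)$. Choosing $\theta$ small in terms of $\delta$ proves the theorem. ∎

## 9. Concluding remarks

Theorem 1.1 gives the exact hitting time for covers of size at most $n+1$. For partial transversals of size $n-1$, it gives only an upper bound, since one may appear while a line is still empty. However, none appears while two rows are empty. So this hitting time is $n\log n+O(n)$ in probability, for every Latin square.

Theorem 1.2 does not extend to all Latin squares that have a transversal. Ghafari and Wanless [GW24] constructed squares of every large even order whose transversals all share linearly many cells. For such a square, whp $\tau_{\rm T}=(1-o(1))n^2$. Our argument also does not settle Ryser's conjecture for odd $n$. It produces many possible triples of missed vertices, but for a general square it does not show that one of them is a cell.

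It is natural to ask for the analogue of Theorem 1.1 in a Steiner triple system, with a matching that misses at most four points. The proof of (P6) uses the tripartite structure to make $W_{i+2}$ independent of $P_i$ and $Q_{i+1}$, so that step would need a different argument.
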